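\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{mtheorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cL}{\mathcal{L}}

\title[Random conservation laws with non-convex flux]
{Random conservation laws with non-convex flux: stationary measures, exponential synchronization and a limit theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider scalar conservation laws on the circle with additive white-in-time forcing and viscosity $\nu\in[0,1]$. The flux may be non-convex, and it may be bounded or grow like any power. Under two qualitative nonlinearity conditions, we prove that each value of the mean carries exactly one stationary measure. When a suitable finite set of Fourier modes is forced, solutions synchronize exponentially fast, at a rate independent of $\nu$. Exponential mixing and a functional central limit theorem follow.
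\end{abstract}

\maketitle

\section{Introduction}

This paper treats the randomly forced conservation law
\begin{equation}\label{scl}
du+f(u)_x\,dt=\nu u_{xx}\,dt+dW,\qquad x\in\T=\R/\mathbb{Z},\quad 0\le\nu\le1,
\end{equation}
as a random iteration of maps. Here $W$ is a Wiener process which is smooth in $x$ and has zero spatial mean. The solution maps over consecutive unit time intervals are independent and identically distributed. They preserve the mean and the pointwise order, and they do not increase $L^1$ distances. The basic questions are whether there is a unique stationary measure with a given mean, and how fast the initial condition is forgotten. These questions are hardest at $\nu=0$, where only shocks can remove the energy supplied by the noise.

The subject began with the Burgers flux $f(u)=u^2/2$, in the work of Sinai \cite{Sinai} for $\nu>0$ and of E, Khanin, Mazel and Sinai \cite{EKMS} for $\nu=0$. Exponential convergence for the inviscid Burgers equation was proved by Boritchev \cite{Bor16} and, for kick forcing in any dimension, by Iturriaga, Khanin and Zhang \cite{IKZ}. The question of a rate independent of $\nu$ was raised in \cite{GIKP}; see \cite{KZZ} for deterministic kicks. Strongly convex fluxes were studied in \cite{Bor13}. All these works rest on convexity, through the Hopf--Cole transform, action minimizers or one-sided gradient bounds.

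Much less is known for a non-convex flux. For fixed $\nu>0$, the stationary measure exists and is unique by \cite{MR}. For $\nu=0$, the reference result is due to Debussche and Vovelle \cite{DV15}; see also the survey \cite{CP}. They work in any dimension, under a quantitative non-degeneracy condition on $f'$. They prove existence when $|f''(u)|\le C(1+|u|)$ and uniqueness when $f''$ is bounded. This leaves open uniqueness for $f(u)=u^3$, existence for $f(u)=u^4-u^2$, and the speed of convergence. To our knowledge, no rate of mixing has been proved for \eqref{scl} with $\nu=0$ and a flux that is neither convex nor concave.

We answer these questions on the circle. Theorem \ref{stability} gives existence and uniqueness for a class of fluxes that contains every nonlinear polynomial, as well as bounded fluxes such as that of Buckley and Leverett. Theorem \ref{sync}, our main result, gives exponential synchronization for the same class, uniformly in $\nu\in[0,1]$.

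The exponential rate comes from an idea of Matias and Silva \cite{MS}, which builds on the splitting condition of Dubins and Freedman \cite{DF}. For random monotone maps of $\R^k$, they assume that two events of positive probability produce strictly ordered, hence disjoint, images. A given point is missed by at least one of the two images. Integrating this fact against an \emph{arbitrary} finite measure, they obtain geometric decay with no estimate of a Lyapunov exponent.

Their condition cannot hold for the solution maps of \eqref{scl}, because two ordered functions with the same mean are equal. We apply the idea to the backward characteristics instead. We construct eight events of positive probability on which these characteristics are gathered into eight disjoint arcs. For two solutions $u$ and $u'$, one of the arcs carries at most an eighth of the measure $|u-u'|\,dx$. On the corresponding event, the positive and negative parts of $u-u'$ outside that arc largely cancel. Between two such events we use only that distances do not increase, so the structure of non-convex shocks never has to be described. The closest earlier argument is that of Boritchev and Khanin \cite{BK}, who use a separation property for minimizers of the inviscid Burgers equation.

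Two further estimates bring the solutions to a state from which these events can be prepared. The first is a Lyapunov bound for the $L^1$ norm. It uses an interaction functional of the type employed by Golse and Perthame \cite{GP} after Varadhan. The second shows that a long period of weak noise makes a solution uniformly close to its mean. It is a viscous and forced relative of the length estimate of Marconi \cite{Mar}; periods of weak noise are also used in \cite{Bor13,DV15}. Both estimates use the nonlinearity of $f$ only on a compact interval, which is why the growth exponent of $f$ plays no role.

\subsection*{Organization of the paper}
Section \ref{results} contains the setting and the statements. The two estimates just described and Theorem \ref{stability} are proved in Section \ref{p1}. Section \ref{p2} constructs the splitting events and proves Theorem \ref{sync} and Corollary \ref{mixing}. The limit theorem is derived in Section \ref{p3}.

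\section{Statements of results}\label{results}

\subsection{General setting}
Let $f\in C^\infty(\R)$, with $f''$ of at most polynomial growth. The noise is
\[
W(t,x)=\sum_{k\ge1}g_k(x)\beta_k(t),
\]
where the $\beta_k$ are independent two-sided Brownian motions on $(\Omega,\mathbb P)$, the $g_k$ have zero mean, and $\sum_k\|g_k\|_{C^r}<\infty$ for every $r$. We write $\|\cdot\|$ for the norm of $L^1(\T)$. We fix $m\in\R$ and let $L_m$ be the set of functions in $L^1(\T)$ with mean $m$.

We use the following standard facts; see \cite{MR} for $\nu>0$ and \cite{DV10,DV15} for $\nu=0$.
\begin{enumerate}
\item[(F1)] For $\nu>0$ and smooth initial data, \eqref{scl} has a unique global solution, and $u-W$ is $C^1$ in $t$ and smooth in $x$. By It\^o's formula, $\E\sup_{t\le T}\|u(t)\|_{L^q}^q$ is bounded uniformly in $\nu$ for all finite $T$ and $q\ge2$.
\item[(F2)] As $\nu\to0$, these solutions converge in $L^1(\Omega\times[0,T]\times\T)$ to the unique kinetic (entropy) solution for $\nu=0$, whose paths are continuous in $L^1$.
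\item[(F3)] For $\nu\in[0,1]$, the solution maps $S^\nu_{s,t}$ preserve the mean and almost surely do not increase $L^1$ distances. They therefore extend to $L_m$, where they define a Feller Markov process.
\end{enumerate}
We abbreviate $S^\nu_{0,t}$ to $S^\nu_t$ or $S_t$. Our nonlinearity conditions are the following.

\begin{assumption}\label{flux}
\emph{(a)} There is no affine function $\ell$ with $f-\ell\in L^1(\R)$.

\emph{(b)} For every $\delta>0$, $f$ is affine neither on $[m-\delta,m]$ nor on $[m,m+\delta]$.
\end{assumption}

These conditions hold for every $m$ if $f$ is a polynomial of degree at least two. They also hold for $\sin u$, for $\arctan u$, and for the Buckley--Leverett flux $u^2/(u^2+(1-u)^2)$.

\subsection{Stationary measures}
For a probability measure $\varsigma$ on $L_m$, let $T^\nu_t\varsigma$ be the law at time $t$ of the solution with initial law $\varsigma$. The measure $\varsigma$ is \emph{stationary} if $T_t^\nu\varsigma=\varsigma$ for all $t\ge0$. We denote by $\mathcal W_1$ the Wasserstein distance associated with $\|\cdot\|$. Our first theorem needs no non-degeneracy of the noise.

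\begin{mtheorem}\label{stability}
Suppose that Assumption \ref{flux} holds.
\begin{enumerate}
\item[(i)] There are measurable maps $\pi^\nu\colon\Omega\to L_m$ such that, for every $u_0\in L_m$,
\[
\lim_{t\to\infty}\ \sup_{0\le\nu\le1}\E\|S^\nu_{-t,0}u_0-\pi^\nu\|=0.
\]
\item[(ii)] The law $\mu^\nu$ of $\pi^\nu$ is the only stationary measure on $L_m$, and $T^\nu_t\varsigma\to\mu^\nu$ weakly for every initial law $\varsigma$.
\item[(iii)] $\mathcal W_1(\mu^\nu,\mu^0)\to0$ as $\nu\to0$.
\end{enumerate}
\end{mtheorem}

In dimension one, this removes the cubic and quadratic growth restrictions of \cite{DV15}.

\subsection{Synchronization}
Let $E_N$ be the span of $\cos2\pi jx$ and $\sin2\pi jx$ for $1\le j\le N$. We say that $W$ \emph{forces the first $N$ modes} if $E_N$ is contained in the linear span of the $g_k$. The amplitudes may be arbitrarily small.

\begin{mtheorem}\label{sync}
Suppose that Assumption \ref{flux} holds. There is an integer $N$, depending only on $f$ and $m$, with the following property. If $W$ forces the first $N$ modes, then there are $C,c,\lambda>0$ such that
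\begin{equation}\label{main}
\E\|S^\nu_tu_0-S^\nu_tu_0'\|\le Ce^{\lambda(\|u_0\|+\|u_0'\|)}\,e^{-ct}\,\|u_0-u_0'\|
\end{equation}
for all $\nu\in[0,1]$, $t\ge0$ and $u_0,u_0'\in L_m$. If $f''(m)\neq0$, one can take $N=1$.
\end{mtheorem}

Some nonlinearity is needed, since for affine $f$ and $\nu=0$ the distance between two solutions is constant. Some noise is needed too, since solutions of the unforced inviscid Burgers equation decay only like $1/t$.

\subsubsection{Exponential mixing}
The estimate \eqref{main} has the following consequences for trajectories and for laws.

\begin{corollary}\label{mixing}
In the setting of Theorem \ref{sync}, let $\nu\in[0,1]$ and $u_0,u_0'\in L_m$.
\begin{enumerate}
\item[(i)] There is a random variable $\Xi$, with expectation bounded uniformly in $\nu$, such that almost surely $\|S^\nu_tu_0-S^\nu_tu_0'\|\le\Xi e^{-ct/2}$ for all $t\ge0$.
\item[(ii)] $\mathcal W_1(T^\nu_t\delta_{u_0},\mu^\nu)\le C'e^{2\lambda\|u_0\|}e^{-ct}$, with $C'$ independent of $\nu$, $u_0$ and $t$.
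\end{enumerate}
\end{corollary}

\subsection{Functional central limit theorem}
Fix $\nu\in[0,1]$ and put $PF(u)=\E F(S^\nu_1u)$.

\begin{mtheorem}\label{fclt}
In the setting of Theorem \ref{sync}, let $F\colon L_m\to\R$ be Lipschitz with $\int F\,d\mu^\nu=0$.
\begin{enumerate}
\item[(i)] The Poisson equation $\chi-P\chi=F$ has a solution $\chi\in L^2(\mu^\nu)$, whose norm is at most a constant independent of $\nu$ times the Lipschitz constant of $F$.
\item[(ii)] For every $u_0\in L_m$, the processes $n^{-1/2}\sum_{1\le j\le nt}F(S^\nu_ju_0)$ converge in law in $D[0,\infty)$ to a Brownian motion with variance $\int(\chi^2-(P\chi)^2)\,d\mu^\nu\ge0$.
\end{enumerate}
\end{mtheorem}

\begin{remark}
Our proofs are one-dimensional and do not address the growth restrictions of \cite{DV15} in higher dimensions. We do not claim that Assumption \ref{flux} is necessary.
\end{remark}

\section{Proof of Theorem \ref{stability}}\label{p1}

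Replacing $u$ by $u-m$ and $f$ by $f(m+\cdot)-f(m)$, we assume from now on that $m=0$ and $f(0)=0$. Unless stated otherwise, $\nu\in(0,1]$ and initial data are smooth with zero mean. No constant depends on $\nu$.

Let $a(t,x)$ be a drift on $[0,T]\times\T$, with $a$ and $a_x$ continuous. The \emph{backward characteristic} from $(T,z)$ is the diffusion
\[
dY_s=-a(T-s,Y_s)\,ds+\sqrt{2\nu}\,db_s,\qquad Y_0=z,
\]
where $b$ is an auxiliary Brownian motion. We write $\bP$ and $\bE$ for probability and expectation over auxiliary Brownian motions, with the forcing fixed. With $\cL=\partial_t+a\partial_x-\nu\partial_x^2$, It\^o's formula gives, for every $C^{1,2}$ function $D$,
\begin{equation}\label{dynkin}
D(T,z)=\bE D(0,Y_T)+\bE\int_0^T\cL D(T-s,Y_s)\,ds .
\end{equation}

We begin with the Lyapunov bound.

\begin{lemma}\label{lyap}
There are $\tau,\lambda,K>0$ and $\gamma\in(0,1)$ such that $\Psi(u)=e^{4\lambda\|u\|}$ satisfies
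\[
\E\Psi(S_{n\tau}u_0)\le\gamma\Psi(u_0)+K\quad(n\ge1),\qquad
\sup_{t\ge0}\E\Psi(S_tu_0)\le K\Psi(u_0).
\]
\end{lemma}

\begin{proof}
Put $\sigma^2(x)=\sum_kg_k(x)^2$ and $B=\max\sigma^2$. There is $\theta\in C_c^\infty(\R)$ with
\[
|\theta''|\le1,\qquad A:=\int_\R\theta''f\ge8B+12 .
\]
Indeed, otherwise the functional $\theta''\mapsto\int\theta''f$ would be bounded for the supremum norm. By the Hahn--Banach theorem it would be given by a finite signed measure. That measure would differ from $f\,dx$ by an affine function, contrary to Assumption \ref{flux}(a).

Below, $C$ may depend on $\theta$, $f$ and the $g_k$, but not on $\tau$ or $u_0$. Let $u(t)=S_tu_0$, $\bar u(t)=S_t0$ and $V=\|u_0\|$.

\emph{Step 1: an entropy inequality.} Let $2L=\int|\theta''|$. Choose $\eta$ with $\eta''=|\theta''|$ and $\eta(s)-L|s|$ bounded. Set
\[
\mathcal D_{s,t}=\nu\int_s^t\!\!\int_\T|\theta''(u)|u_x^2 .
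\]
It\^o's formula for $\int\eta(u)\,dx$ gives
\begin{equation}\label{entropy}
L\|u(t)\|+\mathcal D_{s,t}\le L\|u(s)\|+C+\tfrac12B(t-s)+M_t-M_s,
\end{equation}
where $M$ is a continuous martingale with $M_0=0$ and $\langle M\rangle_t\le Ct$. Applied to $\bar u$, this shows that $\|\bar u(t)\|$ has all exponential moments, uniformly in $\nu$ and locally uniformly in $t$. It\^o's formula for $\int\bar u^2\,dx$ also gives $\E\|\bar u(t)\|\le\sqrt{Bt}$.

\emph{Step 2: an interaction functional.} Let $G_k$ be the primitive of $g_k$ with zero mean. Define $\varphi$ by
\[
\varphi_x=u,\qquad d\varphi=(\nu u_x-f(u))\,dt+\sum_kG_k\,d\beta_k,\qquad\int_\T\varphi(0,x)\,dx=0,
\]
and define $\bar\varphi$ from $\bar u$ in the same way. The difference $\varphi-\bar\varphi$ solves a linear parabolic equation with no zero-order term. Hence $\|\varphi(t)-\bar\varphi(t)\|_\infty\le V$. The mean of $\bar\varphi(t)$ is $-\int_0^t\int f(\bar u)$, and its oscillation is at most $\|\bar u(t)\|$. By (F1), $\E\sup_{t\le\tau}\|\bar\varphi(t)\|_\infty$ is therefore bounded uniformly in $\nu$ for each $\tau$.

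Let $\Theta(s)=\int_{-\infty}^s\theta'f'$. It equals $0$ near $-\infty$ and $-A$ near $+\infty$. We have
\[
d\theta(u)=\bigl[-\Theta(u)_x+\nu\theta(u)_{xx}+\theta''(u)(\tfrac12\sigma^2-\nu u_x^2)\bigr]dt+\theta'(u)\,dW .
\]
Put $Q=\int\theta(u)\varphi\,dx$. Integrating by parts and using $\int\theta(u)u_x\,dx=0$, we get
\[
dQ=\int_\T\Bigl[\Theta(u)u+\varphi\,\theta''(u)(\tfrac12\sigma^2-\nu u_x^2)-\theta(u)f(u)+\theta'(u)\sum_kg_kG_k\Bigr]dx\,dt+dM',
\]
where $M'_0=0$ and $d\langle M'\rangle_t\le C(1+\|\varphi(t)\|_\infty^2)\,dt$. The last two terms in the bracket are bounded. Since $u$ has zero mean, $\int\Theta(u)u\,dx\le-\frac A2\|u\|+C$.

\emph{Step 3: large solutions decrease.} Let $\tau\ge1$, and let $V\ge\tau$ be large depending on $\tau$. Apply Doob's inequality to $M$, and to $M'$ stopped when $\|\varphi\|_\infty$ exceeds $2V$. With probability at least $1/2$, we have on $[0,\tau]$
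\[
\|\varphi\|_\infty\le2V,\qquad|M|\le C\sqrt\tau,\qquad|M'|\le CV\sqrt\tau .
\]
Call this event $\mathcal G$. On $\mathcal G$, Step 2 gives
\[
\frac A2\int_0^\tau\|u(t)\|\,dt\le V\bigl(B\tau+2\mathcal D_{0,\tau}+C\sqrt\tau\bigr).
\]
Suppose first that $\|u\|\ge V/2$ throughout $[0,\tau]$. Then \eqref{entropy} yields
\[
\tfrac14A\tau\le2B\tau+2L(V-\|u(\tau)\|)+C\sqrt\tau .
\]
For $\tau$ large, this implies $\|u(\tau)\|\le V-\tau/L$. Suppose instead that $\|u(s)\|<V/2$ for some $s\le\tau$. Then \eqref{entropy} gives $\|u(\tau)\|\le V/2+C\tau$, and the same conclusion holds for $V$ large.

By (F3), we always have $\|u(\tau)\|\le V+\|\bar u(\tau)\|$. Thus, for $V\ge V_0(\tau)$,
\[
\|u(\tau)\|-V\le\Delta:=\|\bar u(\tau)\|-(\tau/L)\mathbf 1_{\mathcal G}.
\]
Fix $\tau$ so large that $\E\Delta\le\sqrt{B\tau}-\tau/(2L)\le-1$. The exponential moments of $|\Delta|$ are uniformly bounded, so $\E e^{4\lambda\Delta}\le\gamma<1$ for some small $\lambda>0$. For $V<V_0$, the quantity $\E\Psi(u(\tau))$ is bounded. This proves the first assertion for $n=1$, and iteration gives it for all $n$, with a larger $K$. The second assertion follows by using $\|S_tu_0\|\le\|u_0\|+\|\bar u(t)\|$ between multiples of $\tau$.
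\end{proof}

The next lemma is deterministic. It needs no bound on $\|u_0\|_\infty$.

\begin{lemma}\label{quiet}
For all $R,\delta>0$ there are $T,\varepsilon>0$ such that $\|u_0\|\le R$ and $\sup_{0\le t\le T}\|W(t)\|_{C^2}\le\varepsilon$ imply $\|S_Tu_0\|_\infty\le\delta$.
\end{lemma}

\begin{proof}
We prove that $S_Tu_0\le\delta$ for every large $T$ and every $\varepsilon$ that is small depending on $T$. The lower bound then follows by changing $u$ to $-u$. The function $v=u-W$ solves
\[
v_t+f(v+W)_x=\nu v_{xx}+\nu W_{xx}.
\]
By Assumption \ref{flux}(b), there are $\alpha>0$ and $\theta\in C_c^\infty((\alpha,\delta/2))$ with $A:=\int\theta f''>0$. Constants in this proof depend only on $\theta$ and $f$.

We first bound the dissipation. Let $\eta$ vanish on $(-\infty,\alpha]$ and satisfy $\eta''=|\theta''|$. Put $Z(s,w)=\int_{-\infty}^s\eta''(\xi)f(\xi+w)\,d\xi$. Then
\[
\frac d{dt}\int_\T\eta(v)=-\nu\int_\T\eta''(v)v_x^2-\int_\T Z_w(v,W)W_x+\nu\int_\T\eta'(v)W_{xx}.
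\]
Both $Z_w$ and $\eta'$ are bounded for $|w|\le1$. Hence
\begin{equation}\label{diss}
\nu\int_0^T\!\!\int_\T|\theta''(v)|v_x^2\le CR+C\varepsilon T .
\end{equation}

Suppose that $v(T,x_0)>3\delta/4$ for some $x_0$. We claim that there is a smooth curve $X\colon[0,T]\to\T$ with $v(t,X_t)>\delta/2$ for all $t$. Let $\ell(t)=\delta/2+\delta t/(4T)$ and $y=v-\ell$, and put $a=\int_0^1f'(\ell+W+sy)\,ds$. For small $\varepsilon$,
\[
y_t+(ay)_x-\nu y_{xx}=-\ell'-f'(\ell+W)W_x+\nu W_{xx}\le0 .
\]
Let $Y$ be the backward characteristic of $a$ from $(T,x_0)$. The process
\[
y(T-s,Y_s)\exp\Bigl(-\int_0^sa_x(T-r,Y_r)\,dr\Bigr)
\]
is a bounded submartingale with a positive initial value. By optional stopping, it stays positive on $[0,T]$ with positive probability. Reversing and smoothing one such path proves the claim.

Since $v(T)$ has zero mean, it is nonpositive somewhere. The same argument, applied to $\alpha-\alpha t/(2T)-v$, gives a smooth curve $X'$ on which $v<\alpha$. The two curves never meet, so we may lift them to $\R$ with $X<X'<X+1$.

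Put $\Theta(s,w)=\int_{-\infty}^s\theta'(\xi)f'(\xi+w)\,d\xi$. Then
\[
\theta(v)_t+\bigl[\Theta(v,W)-\nu\theta(v)_x\bigr]_x=-\nu\theta''(v)v_x^2+O(\varepsilon).
\]
The function $\theta(v)$ vanishes near both curves. Moreover, $\Theta(v,W)=-A+O(\varepsilon)$ on $X$ and $\Theta(v,W)=0$ on $X'$. We integrate over the region between the curves and use \eqref{diss}, obtaining
\[
AT\le C(1+R)+C\varepsilon T .
\]
This is false for $T$ large and $\varepsilon$ small. Therefore $u(T)\le3\delta/4+\varepsilon\le\delta$.
\end{proof}

The last lemma turns contraction on balls into exponential decay. It uses a weighted distance, as in \cite{HM}. Write $d_t=\|S_tu_0-S_tu_0'\|$.

\begin{lemma}\label{iterate}
Let $g\colon[0,\infty)\to[0,\infty)$ be continuous and nondecreasing. Suppose that for every $R$ there are $T,p>0$ such that $\E g(d_T)\le(1-p)g(d_0)$ for all $\nu\in(0,1]$ and all smooth data with $\|u_0\|,\|u_0'\|\le R$. Then there are $C,c>0$ such that
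\[
\E g(d_t)\le Ce^{\lambda(\|u_0\|+\|u_0'\|)}e^{-ct}g(d_0)
\]
for all $\nu\in[0,1]$, $t\ge0$ and $u_0,u_0'\in L_0$.
\end{lemma}

\begin{proof}
First let $\nu>0$ and let the data be smooth. Put $\Psi_t=\Psi(S_tu_0)+\Psi(S_tu_0')$ and $\gamma'=(1+\gamma)/2$. Choose $R$ with $2K\le(\gamma'-\gamma)e^{4\lambda R}$, and take the corresponding $T$ and $p$. Since $d_t$ is nonincreasing, we may assume that $T$ is a multiple of $\tau$. Choose $\beta>0$ with $2\beta(e^{4\lambda R}+K)\le p/2$, and set $\rho_t=g(d_t)(1+\beta\Psi_t)$.

If both data have norm at most $R$, then
\[
\E\rho_T\le(1-p+\beta\,\E\Psi_T)\,g(d_0)\le(1-p/2)\rho_0 .
\]
Otherwise $\E\Psi_T\le\gamma'\Psi_0$, and
\[
\E\rho_T\le g(d_0)(1+\beta\gamma'\Psi_0)\le\frac{1+\beta\gamma'}{1+\beta}\,\rho_0 .
\]
The Markov property now gives $\E g(d_t)\le\min\{1,C\Psi_0e^{-4ct}\}\,g(d_0)$ for some $c>0$. The assertion follows from $\min\{1,s\}\le s^{1/4}$.

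By (F2) and Fatou's lemma, the estimate holds for $\nu=0$ at almost every $t$, and then at every $t$ by continuity of the paths. It extends to $L_0$ by (F3).
\end{proof}

The same limiting argument extends the bound $\sup_t\E\Psi(S_tu_0)\le K\Psi(u_0)$ to all $\nu\in[0,1]$ and $u_0\in L_0$.

\subsection{Proof of Theorem \ref{stability}}
The event in Lemma \ref{quiet} has positive probability, and $d_T\le2\delta$ on it. So Lemma \ref{iterate} applies to $g(s)=(s-2\delta)_+$. For every $\delta>0$, this gives
\begin{equation}\label{weak}
\E d_t\le2\delta+C_\delta e^{2\lambda(\|u_0\|+\|u_0'\|)}e^{-c_\delta t},\qquad0\le\nu\le1 .
\end{equation}
Apply this on $[-t,0]$ with $u_0'=S_{-t-s,-t}0$. This function is independent of the later noise, and $\E\Psi(u_0')\le K$. We find that $\E\|S_{-t,0}u_0-S_{-t-s,0}0\|\to0$ as $t\to\infty$, uniformly in $s\ge0$ and in $\nu$. This proves (i). Fatou's lemma also gives
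\begin{equation}\label{moment}
\int e^{4\lambda\|u\|}\,d\mu^\nu(u)\le K .
\end{equation}

Since $S_tu_0$ and $S_{-t,0}u_0$ have the same law, $T_t^\nu\delta_{u_0}\to\mu^\nu$ weakly for every $u_0$. By dominated convergence, $T^\nu_t\varsigma\to\mu^\nu$ for every $\varsigma$. Together with the Feller property, this proves (ii).

Finally,
\[
\mathcal W_1(\mu^\nu,\mu^0)\le2\sup_{\nu'}\E\|S^{\nu'}_{-t,0}0-\pi^{\nu'}\|+\E\|S^\nu_t0-S^0_t0\| .
\]
Average over $t\in[T,T+1]$, let $\nu\to0$ using (F2), and then let $T\to\infty$. This proves (iii). \qed

\section{Proof of Theorem \ref{sync}}\label{p2}

A \emph{path} is a continuous map $H$ from an interval $[0,T]$ to the smooth functions on $\T$ with zero mean, such that $H(0)=0$. The solution \emph{driven by} $H$ is the classical solution of $(u-H)_t+f(u)_x=\nu u_{xx}$. In this section, backward characteristics and the operator $\cL$ always refer to the drift $a=f'(u)$.

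\begin{definition}\label{focus}
A path $h$ on $[0,T]$ \emph{focuses on} an open arc $I$ if there is $\varepsilon>0$ with the following property. Whenever
\begin{equation}\label{tube}
0<\nu\le\varepsilon,\qquad\|u_0\|_\infty\le\varepsilon,\qquad\sup_{t\le T}\|H(t)-h(t)\|_{C^2}\le\varepsilon,
\end{equation}
the solution driven by $H$ exists on $[0,T]$, and the backward characteristic from every point $(T,z)$ satisfies $\bP(Y_T\in I)\ge7/8$.
\end{definition}

Paths that focus on disjoint arcs take the place of the ordered images in \cite{MS}. We first show that focusing causes cancellation outside the arc.

\begin{lemma}\label{cancel}
Suppose that $h$ focuses on $I$, and that \eqref{tube} holds for two initial data $u_0,u_0'$. Then the solutions driven by $H$ satisfy
\[
\|u(T)-u'(T)\|\le2\int_I|u_0-u_0'|\,dx+\tfrac14\|u_0-u_0'\| .
\]
\end{lemma}

\begin{proof}
Put $q_0=u_0-u_0'$. For $s\in[0,1]$, let $u^s$ be the solution with initial value $u_0'+sq_0$. It also satisfies \eqref{tube}. The derivative $q=\partial_su^s$ solves
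\begin{equation}\label{linear}
q_t+(aq)_x=\nu q_{xx},\qquad q(0)=q_0,\qquad a=f'(u^s).
\end{equation}
It suffices to bound $\|q(T)\|$ for each $s$. Equation \eqref{linear} is the forward equation of the diffusion $dX=a(t,X)\,dt+\sqrt{2\nu}\,db$. Lift this diffusion to $\R$, and let $p_x$ and $F_x$ be the density and the distribution function of $X_T$ when $X_0=x$.

The distribution function of $X_t$ solves $\cL F=0$ with initial value $\mathbf 1_{[x,\infty)}$. Hence $F_x(z)=\bP(Y_T\ge x)$, where $Y$ is the lifted backward characteristic from $(T,z)$. Let $J=\T\setminus I$, and let $x<y$ lie in one lift of $J$. By Definition \ref{focus}, $0\le F_x-F_y\le1/8$.

Run independent copies $X,X'$ from $x$ and $y$. They cannot change order without meeting, and exchanging them after their first meeting preserves their joint law. This is the reflection argument of \cite{KM}, and it gives
\[
\bP(\text{no meeting by time }T)=2\bP(X_T<X_T')-1=2\int(F_x-F_y)\,dF_y\le\tfrac14 .
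\]
By the coupling inequality, $\int_\R|p_x-p_y|\le1/2$. The same bound holds after projection to $\T$.

Let $\alpha_\pm$ be the masses of the positive and negative parts of $q_0$ on $J$. Put $\alpha=\min\{\alpha_+,\alpha_-\}\le\|q_0\|/2$. Since $q_0$ has zero mean, $|\alpha_+-\alpha_-|\le\int_I|q_0|$. We can therefore write
\[
q_0=\alpha(\varrho_+-\varrho_-)+e,
\]
where $\varrho_\pm$ are probability densities on $J$ and $\|e\|\le2\int_I|q_0|$. At time $T$, the first term has evolved to a function of norm at most $\alpha/2$. The norm of the second term has not increased.
\end{proof}

To construct focusing paths, we steer the solution along a prescribed path $U$. Set
\[
h_U(t)=U(t)+\int_0^tf(U(s))_x\,ds .
\]

\begin{lemma}\label{track}
Let $U$ be a path on $[0,T]$. There is $C$, depending only on $f$ and on upper bounds for $T$ and $\sup_t\|U(t)\|_{C^2}$, such that the following holds. If \eqref{tube} holds with $h=h_U$ and $\varepsilon\le1/C$, then the solution exists on $[0,T]$ and $|u-U|\le C\varepsilon$. If $U=0$, the condition $\nu\le\varepsilon$ can be replaced by $\nu\le1$.
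\end{lemma}

\begin{proof}
Put $w=H-h_U$ and $v=u-U-w$. Then
\[
\cL v=(f'(U)-f'(u))U_x-f'(u)w_x+\nu(U+w)_{xx}.
\]
As long as $|v|\le1$, the right side is $O(|v|+\varepsilon)$. The maximum principle and Gronwall's inequality give the bound. A bounded solution can always be continued.
\end{proof}

Let $I_0=(7/16,9/16)$. Its complement in $\T$ is $J_0=[-7/16,7/16]$.

\begin{lemma}\label{general}
If $f$ is not affine, some path focuses on $I_0$.
\end{lemma}

\begin{proof}
Choose $\xi$ with $f''(\xi)\ne0$. Replacing $u$ by $-u$ and $f$ by $-f(-\cdot)$ does not change the characteristics. We may therefore assume that $f''\ge\kappa>0$ on an interval $[\xi-2\delta,\xi+2\delta]$ with $\delta>0$. Define, in this order,
\[
B_0=2(|\xi|+\delta),\qquad\Lambda=\max_{|s|\le B_0+2}|f'(s)|,\qquad T=\frac1{128\Lambda},
\]
\[
\Gamma=\frac{32}{\kappa T},\qquad r=\min\Bigl\{\frac\delta{4\Gamma},\frac1{64}\Bigr\}.
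\]
Choose a smooth function $\zeta$ on $\T$ with zero mean and $|\zeta|\le B_0$, such that:
\begin{itemize}
\item on $[-1/4,1/4]$, $\zeta$ is nonincreasing and takes values in $[\xi-\delta,\xi+\delta]$;
\item on $[-2r,2r]$, $\zeta'=-\Gamma$.
\end{itemize}
The path will first compress $J_0$ into $(-r,r)$ and produce the profile $\zeta$. It will then let a shock absorb that short interval. Below, $o(1)$ denotes quantities that tend to zero with $\varepsilon$, uniformly under \eqref{tube}.

\emph{Step 1: compression.} Put $c_0=f'(\xi)$. For small $\omega>0$, there is a smooth function $U_*$ with zero mean such that
\[
f'(U_*(y))=c_0-\omega y\qquad\text{for }|y|\le15/32 .
\]
Choose $t_*>0$ with $c_0t_*\in\mathbb Z$ and $e^{-\omega t_*}<r$. In time $t_*$, the flow of $\dot x=f'(U_*(x-c_0t))$ on $\T$ maps $[-15/32,15/32]$ into $(-r/2,r/2)$.

Precede the motion $U_*(x-c_0t)$ by a linear interpolation from $0$ to $U_*$, and follow it by one from $U_*$ to $\zeta$. If both interpolations are fast enough, we obtain a path $U$ on some interval $[0,t_1]$ such that $U(t_1)=\zeta$ and the flow of $f'(U)$ maps $J_0$ into $(-r,r)$. Define $h=h_U$ on $[0,t_1]$, and keep $h$ constant on $[t_1,t_1+T]$.

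By Lemma \ref{track}, $u=U+o(1)$ on $[0,t_1]$. The field $f'(U)$ is Lipschitz in $x$ and $\nu\le\varepsilon$. By Gronwall's inequality, backward characteristics stay within $o(1)$ of its backward flow with probability $1-o(1)$. This backward flow maps $\T\setminus(-r,r)$ onto a compact subset of $I_0$. Hence a backward characteristic from $(t_1,z)$, with $z\notin(-r,r)$, ends in $I_0$ with probability $1-o(1)$.

\emph{Step 2: confinement.} Relabel $[t_1,t_1+T]$ as $[0,T]$. Let $w$ be the increment of $H$ on this interval, so that $\|w(t)\|_{C^2}\le2\varepsilon$. The function $v=u-w$ satisfies
\begin{equation}\label{free}
\cL v=-f'(u)w_x+\nu w_{xx},\qquad v(0)=\zeta+o(1).
\end{equation}
By the maximum principle, $|u|\le B_0+2$ for small $\varepsilon$. So, with probability $1-o(1)$, a backward characteristic moves by at most $1/128+o(1)$. Applying \eqref{dynkin} to \eqref{free} on $[0,t]$, we obtain
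\begin{equation}\label{window}
u(t,x)\in[\xi-2\delta,\xi+2\delta]\qquad\text{for }|x|\le1/8,\quad0\le t\le T.
\end{equation}

\emph{Step 3: absorption.} We show that, from every point $(T,z)$,
\begin{equation}\label{avoid}
\bP(Y_T\in[-r,r])\le1/32+o(1).
\end{equation}
Take $|z|\le1/2$. If $|z|>1/32$, this follows from Step 2. If $|z|\le1/32$, then $Y$ stays in $[-1/16,1/16]$ with probability $1-o(1)$. Let $\psi$ be a periodic function with
\begin{equation}\label{psi}
\psi_x=v,\qquad\psi_t+f(u)=\nu\psi_{xx}+\nu w_x .
\end{equation}
Put $r_t=r(1-t/T)$, $u_\pm=u(t,x\pm r_t)$ and
\[
D(t,x)=\psi(t,x+r_t)+\psi(t,x-r_t)-2\psi(t,x).
\]
A direct computation gives
\[
\cL D=\sum_\pm\Bigl[f(u)+f'(u)(u_\pm-u)-f(u_\pm)\mp\frac rT(u_\pm-u)\Bigr]+o(1).
\]
This expression is bounded everywhere. For $|x|\le1/16$, \eqref{window} shows that each bracket is at most
\[
-\frac\kappa2(u_\pm-u)^2+\frac rT|u_\pm-u|\le\frac{r^2}{2\kappa T^2}.
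\]
Also $D(T,\cdot)=0$, and
\[
D(0,y)=\int_0^r\bigl(\zeta(y+s)-\zeta(y-s)\bigr)\,ds+o(1).
\]
The integral is nonpositive for $|y|\le1/16$ and equals $-\Gamma r^2$ for $|y|\le r$. Formula \eqref{dynkin} now gives
\[
0\le-\Gamma r^2\,\bP(Y_T\in[-r,r])+\frac{r^2}{\kappa T}+o(1),
\]
which is \eqref{avoid}.

By \eqref{avoid}, Step 1 and the Markov property, every backward characteristic over the whole time interval ends in $I_0$ with probability at least $31/32-o(1)$.
\end{proof}

When $f''(0)\ne0$, a single small impulse is enough.

\begin{lemma}\label{onemode}
If $f''(0)\ne0$, some path with values in $E_1$ focuses on $I_0$.
\end{lemma}

\begin{proof}
As before, assume that $f''\ge\kappa>0$ on $[-2\delta,2\delta]$, and put $c_0=f'(0)$. Let
\[
\Phi(x)=\frac\delta{2\pi}(1+\cos2\pi x),\qquad\zeta=\Phi'.
\]
Then $0\le\Phi(x)\le\pi\delta(x-1/2)^2$ on $\R$. There is $\Phi_0>0$ such that $\Phi\ge\Phi_0$ on $\T\setminus(15/32,17/32)$. Put $T=2/(\kappa\Phi_0)$, and let $h(t)=\min\{t/t_0,1\}\,\zeta$ on $[0,t_0+T]$. In this proof, $o(1)$ refers to the limit $\varepsilon,t_0\to0$.

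Apply Lemma \ref{track} on $[0,t_0]$ with $U=h$, noting that $h_U-h=O(t_0)$ in $C^2$. It gives $u(t_0)=\zeta+o(1)$. During this time, characteristics move by $o(1)$ in probability.

Relabel the remaining interval as $[0,T]$. Define $w$, $v$ and $\psi$ as in \eqref{free} and \eqref{psi}, with $\psi(0)=\Phi+o(1)$. The maximum principle gives $|u|\le2\delta$, so $f(u)\ge c_0u+\kappa u^2/2$. Hence
\[
\psi_t+c_0\psi_x+\tfrac\kappa2\psi_x^2\le\nu\psi_{xx}+o(1).
\]
Compare $\psi$ on $\R$ with the function
\[
\frac{(x-1/2-c_0t)^2}{2\kappa(t+s_0)}+o(1)(1+t),\qquad s_0=\frac1{2\pi\delta\kappa}.
\]
For a suitable constant $o(1)$, this is a supersolution that dominates $\psi$ at $t=0$. By periodicity, $\psi(T,z)\le1/(8\kappa T)+o(1)$ for every $z$.

Convexity also gives $\cL\psi=uf'(u)-f(u)+o(1)\ge-o(1)$. By \eqref{dynkin},
\[
\bE\Phi(Y_T)\le\Phi_0/16+o(1).
\]
Thus $Y_T\in(15/32,17/32)$ with probability at least $15/16-o(1)$. It remains to fix $t_0$ and $\varepsilon$ small.
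\end{proof}

\subsection{Proof of Theorem \ref{sync}}
Let $h$ be the path given by Lemma \ref{general}, defined on $[0,T]$. Its Fourier truncations converge to it in $C([0,T];C^2)$. By Definition \ref{focus}, every path close enough to $h$ also focuses on $I_0$. We may therefore assume that $h$ takes values in $E_N$, with $N$ depending only on the normalized flux. If $f''(0)\ne0$, Lemma \ref{onemode} allows $N=1$. Fix $\varepsilon$ as in Definition \ref{focus}, small enough that Lemma \ref{track} also applies to $U=0$ on $[0,1]$.

For $i=0,\dots,7$, the translate $h_i(t,x)=h(t,x-i/8)$ focuses on $I_i=I_0+i/8$. These eight arcs are disjoint. Suppose that $W$ forces the first $N$ modes. Then
\[
p_1:=\min_i\mathbb P\Bigl(\sup_{0\le t\le T}\|W(t)-h_i(t)\|_{C^2}\le\varepsilon\Bigr)>0 .
\]
Indeed, finitely many of the $\beta_k$ approximate any given continuous paths starting at zero with positive probability, and the independent tail of the series for $W$ is small with positive probability.

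We verify the hypothesis of Lemma \ref{iterate} for $g(s)=s$. Fix $R$, and let $u,u'$ be solutions with $\|u_0\|,\|u_0'\|\le R$. By Lemma \ref{quiet}, there are a time $T_0$ and an event of probability $p_0>0$, determined by the noise on $[0,T_0]$, on which
\[
\|u(T_0)\|_\infty\le\varepsilon,\qquad\|u'(T_0)\|_\infty\le\varepsilon .
\]
We work on this event and condition on the noise up to time $T_0$.

Suppose that $\nu\le\varepsilon$. Consider the measure $\eta=|u(T_0)-u'(T_0)|\,dx$. Each point lies in at most one of the arcs, so
\[
\sum_{i=0}^7\eta(I_i)=\int_\T\sum_{i=0}^7\mathbf 1_{I_i}\,d\eta\le d_{T_0}.
\]
Let $i$ be the first index with $\eta(I_i)\le d_{T_0}/8$. This index is determined by the past. With conditional probability at least $p_1$, the increment of $W$ on $[T_0,T_0+T]$ stays within $\varepsilon$ of $h_i$. In that case Lemma \ref{cancel} gives $d_{T_0+T}\le d_{T_0}/2$. Since distances never increase,
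\[
\E d_{T_0+T}\le(1-p_0p_1/2)\,d_0 .
\]

Suppose now that $\varepsilon<\nu\le1$. Here the classical Doeblin argument applies. With a fixed probability $p_2>0$, the increment of $W$ on $[T_0,T_0+1]$ stays within $\varepsilon$ of zero in $C^2$. By Lemma \ref{track}, the drifts in \eqref{linear} are then uniformly bounded on this interval. For bounded drift and $\nu\in[\varepsilon,1]$, the Gaussian lower bound of Aronson \cite{Ar} shows that the time-one transition density on $\T$ is at least a constant $p_3>0$. So \eqref{linear} multiplies the norm of a function with zero mean by at most $1-p_3$, and
\[
\E d_{T_0+1}\le(1-p_0p_2p_3)\,d_0 .
\]

Thus the hypothesis of Lemma \ref{iterate} holds at time $T_0+T+1$ for all $\nu\in(0,1]$. Its conclusion is \eqref{main}. \qed

\subsection{Proof of Corollary \ref{mixing}}
Put $\Xi=\sum_{n\ge0}e^{c(n+1)/2}d_n$. By \eqref{main}, its expectation is bounded uniformly in $\nu$. Item (i) follows because $d_t$ is nonincreasing.

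For (ii), let $u_0'$ have law $\mu^\nu$ and be independent of the noise after time zero. Then $S_tu_0'$ also has law $\mu^\nu$. We integrate \eqref{main} with respect to $u_0'$ and use \eqref{moment}. \qed

\section{The Poisson equation. Proof of Theorem \ref{fclt}}\label{p3}

Let $\operatorname{Lip}F$ be the Lipschitz constant of $F$. By Corollary \ref{mixing}(ii),
\[
|P^nF(u)|\le C'\operatorname{Lip}F\;e^{2\lambda\|u\|}e^{-cn}.
\]
In view of \eqref{moment}, the series $\chi=\sum_{n\ge0}P^nF$ converges in $L^2(\mu^\nu)$, with a bound independent of $\nu$. Its sum satisfies $\chi-P\chi=F$, which proves (i).

For (ii), we use the martingale decomposition of Gordin and Lif\v sic \cite{GL}, as is done in \cite{MS}. Let $(Z_j)$ be the stationary solution at integer times. It is ergodic, because $\mu^\nu$ is the only $P$-invariant probability measure by Theorem \ref{stability}(ii). We have
\[
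\sum_{j=1}^nF(Z_j)=\sum_{j=1}^n\bigl(\chi(Z_j)-P\chi(Z_{j-1})\bigr)+P\chi(Z_0)-P\chi(Z_n).
\]
The summands on the right are stationary ergodic martingale differences with variance $\int(\chi^2-(P\chi)^2)\,d\mu^\nu$. Their rescaled partial sums converge to a Brownian motion with this variance, by \cite[Theorem 18.3]{Bi}; if the variance is zero, they vanish. Since $P\chi\in L^2(\mu^\nu)$, we also have $n^{-1/2}\max_{j\le n}|P\chi(Z_j)|\to0$ in probability. This proves (ii) for the stationary solution.

For an arbitrary $u_0$, drive $S_ju_0$ and $Z_j$ by the same noise. By \eqref{main} and \eqref{moment}, the series $\sum_j|F(S_ju_0)-F(Z_j)|$ converges almost surely. The two rescaled processes therefore have the same limit. \qed

\begin{thebibliography}{99}

\bibitem{Ar} D.~G. Aronson, \emph{Non-negative solutions of linear parabolic equations}, Ann. Scuola Norm. Sup. Pisa \textbf{22} (1968).

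\bibitem{Bi} P. Billingsley, \emph{Convergence of probability measures}, 2nd ed., Wiley, 1999.

\bibitem{Bor13} A. Boritchev, \emph{Sharp estimates for turbulence in white-forced generalised Burgers equation}, Geom. Funct. Anal. \textbf{23} (2013).

\bibitem{Bor16} A. Boritchev, \emph{Exponential convergence to the stationary measure for a class of 1D Lagrangian systems with random forcing}, arXiv:1601.01937.

\bibitem{BK} A. Boritchev and K. Khanin, \emph{On the hyperbolicity of minimizers for 1D random Lagrangian systems}, Nonlinearity \textbf{26} (2013).

\bibitem{CP} G.-Q. Chen and P.~H.~C. Pang, \emph{Invariant measures for nonlinear conservation laws driven by stochastic forcing}, Chin. Ann. Math. Ser. B \textbf{40} (2019).

\bibitem{DV10} A. Debussche and J. Vovelle, \emph{Scalar conservation laws with stochastic forcing}, J. Funct. Anal. \textbf{259} (2010).

\bibitem{DV15} A. Debussche and J. Vovelle, \emph{Invariant measure of scalar first-order conservation laws with stochastic forcing}, Probab. Theory Related Fields \textbf{163} (2015).

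\bibitem{DF} L.~E. Dubins and D.~A. Freedman, \emph{Invariant probabilities for certain Markov processes}, Ann. Math. Statist. \textbf{37} (1966).

\bibitem{EKMS} W. E, K. Khanin, A. Mazel and Ya. Sinai, \emph{Invariant measures for Burgers equation with stochastic forcing}, Ann. of Math. \textbf{151} (2000).

\bibitem{GP} F. Golse and B. Perthame, \emph{Optimal regularizing effect for scalar conservation laws}, Rev. Mat. Iberoam. \textbf{29} (2013).

\bibitem{GIKP} D. Gomes, R. Iturriaga, K. Khanin and P. Padilla, \emph{Viscosity limit of stationary distributions for the random forced Burgers equation}, Mosc. Math. J. \textbf{5} (2005).

\bibitem{GL} M.~I. Gordin and B.~A. Lif\v sic, \emph{Central limit theorem for stationary Markov processes}, Dokl. Akad. Nauk SSSR \textbf{239} (1978).

\bibitem{HM} M. Hairer and J.~C. Mattingly, \emph{Yet another look at Harris' ergodic theorem for Markov chains}, Seminar on Stochastic Analysis, Random Fields and Applications VI, Birkh\"auser, 2011.

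\bibitem{IKZ} R. Iturriaga, K. Khanin and K. Zhang, \emph{Exponential convergence of solutions for random Hamilton--Jacobi equations}, arXiv:1703.10218.

\bibitem{KM} S. Karlin and J. McGregor, \emph{Coincidence probabilities}, Pacific J. Math. \textbf{9} (1959).

\bibitem{KZZ} K. Khanin, K. Zhang and L. Zhang, \emph{Uniform exponential contraction for viscous Hamilton--Jacobi equations}, arXiv:2104.15036.

\bibitem{Mar} E. Marconi, \emph{Regularity estimates for scalar conservation laws in one space dimension}, J. Hyperbolic Differ. Equ. \textbf{15} (2018).

\bibitem{MR} S. Martel and J. Reygner, \emph{Viscous scalar conservation law with stochastic forcing: strong solution and invariant measure}, NoDEA Nonlinear Differential Equations Appl. \textbf{27} (2020).

\bibitem{MS} E. Matias and E. Silva, \emph{Random iterations of maps on $\R^k$: asymptotic stability, synchronization and functional central limit theorem}, arXiv preprint (2020).

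\bibitem{Sinai} Ya.~G. Sinai, \emph{Two results concerning asymptotic behavior of solutions of the Burgers equation with force}, J. Statist. Phys. \textbf{64} (1991).

\end{thebibliography}

\end{document}
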